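\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\res}{\restriction}
\newcommand{\asdim}{\operatorname{asdim}_B}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\edge}[1]{\xrightarrow{#1}}

\title[Non-free actions of nilpotent monoids and solvable groups]{Borel asymptotic dimension of non-free actions of nilpotent monoids and solvable groups}
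\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every bounded-to-one Borel action of a finitely generated cancellative monoid of polynomial growth has finite Borel asymptotic dimension, and hence generates a hyperfinite equivalence relation. We prove the same for all Borel actions, free or not, of finitely generated solvable groups of finite Pr\"ufer rank and of a class of groups that contains the lamplighters. As a consequence, we answer Weiss's question for every countable amenable group that is linear over the algebraic numbers or over a field of positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A Borel equivalence relation is \emph{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. Weiss \cite{Weiss} asked whether every Borel action of a countable amenable group generates such a relation. In this paper we answer his question for the amenable linear groups over $\overline{\Q}$ and in positive characteristic, and we solve the corresponding problem for bounded-to-one actions of cancellative monoids of polynomial growth.

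Suppose the monoid $P$, which may be a group, acts by Borel maps on the standard Borel space $X$. The equivalence relation \emph{generated} by the action is the least one that contains all pairs $(x,px)$. The action is \emph{bounded-to-one} if for each $p\in P$ there is a finite bound on the sizes of the fibers of $x\mapsto px$. If $P$ has a finite generating set $\Sigma$, the \emph{Borel asymptotic dimension} of the action is that of the graph joining $x$ to $sx$ for $s\in\Sigma$. This notion was introduced in \cite{CJMST} and is recalled in Section \ref{sec:prelim}.

By a theorem of Grigorchuk \cite{Gri}, a finitely generated cancellative monoid has polynomial growth exactly when it has a virtually nilpotent group of fractions. We prove the following.

\begin{theorem}\label{thm:monoids}
Let $P$ be a finitely generated cancellative monoid of polynomial growth, and let $h$ be the Hirsch length of its group of fractions. Then every bounded-to-one Borel action of $P$ has Borel asymptotic dimension at most $h$.
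\end{theorem}

The bound is attained when $P$ acts on its group of fractions \cite{DS}. To state our result for groups, call a function $\N\to\N$ \emph{elementary} if it is bounded by some fixed iterate of $n\mapsto 2^n$. Call a group \emph{thin} if the orders of its $m$-generated subgroups are bounded by an elementary function of $m$. Solvable groups of finite exponent and direct powers of finite groups are thin. A group has \emph{finite Pr\"ufer rank} if there is a bound on the number of elements needed to generate its finitely generated subgroups.

\begin{theorem}\label{thm:groups}
Let $G$ be a finitely generated group, and suppose that either
\begin{enumerate}[(i)]
\item $G$ is virtually solvable and has finite Pr\"ufer rank, or
\item $G$ has a thin normal subgroup with virtually polycyclic quotient.
\end{enumerate}
Then every Borel action of $G$ has finite Borel asymptotic dimension. In case (ii), and in case (i) if $G$ is linear over $\Q$, the dimension is at most the Hirsch length of $G$.
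\end{theorem}

\begin{corollary}\label{cor:main}
Each of the following generates a hyperfinite equivalence relation:
\begin{enumerate}[(i)]
\item any bounded-to-one Borel action of a countable cancellative monoid whose finitely generated submonoids have polynomial growth;
\item any Borel action of a countable group whose finitely generated subgroups satisfy the hypothesis of Theorem \ref{thm:groups}.
\end{enumerate}
The groups in (ii) include the countable amenable subgroups of $\GL_d(K)$, where $K=\overline{\Q}$ or $K$ is any field of positive characteristic. They also include the countable locally polycyclic groups, and the iterated wreath products $A_1\wr(A_2\wr\cdots(A_k\wr\Gamma)\cdots)$ with each $A_i$ finite and $\Gamma$ polycyclic.
\end{corollary}

Weiss's question has been answered for finitely generated groups of polynomial growth \cite{JKL}, abelian groups \cite{GJ}, and locally nilpotent groups \cite{SS}. Conley, Jackson, Marks, Seward, and Tucker-Drob \cite{CJMST} added the polycyclic and the locally virtually nilpotent groups; see \cite{GMRS} for a quantitative form of their method. They also showed that \emph{free} actions have finite Borel asymptotic dimension when the group is virtually solvable of finite Pr\"ufer rank or is the lamplighter $\Z_2\wr\Z$. They removed freeness from the resulting hyperfiniteness theorem for polycyclic groups, through a reduction from \cite{SS}, but left it in place for these larger classes and for increasing unions of them. Theorem \ref{thm:groups} removes it from the dimension theorem itself. This is what lets us pass to increasing unions, and so reach arbitrary actions of groups such as $\Q\rtimes\Q^\times$ and the invertible triangular matrices over $\overline{\Q}$.

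For monoids, the starting point is the theorem of \cite{DJK} that a single Borel function generates a hypersmooth equivalence relation. Shinko, Weilacher, and Yu \cite{SWY} recently proved hyperfiniteness for bounded-to-one actions of commutative monoids (see also \cite{GHZ}). In the finitely generated commutative case, finite Borel asymptotic dimension was then obtained in \cite{Wang1} and, with the sharp bound, in \cite{WYZ}. Without a restriction on fibers, commuting Borel maps need not generate a hypersmooth relation \cite{BILV,Wang2}. Theorem \ref{thm:monoids} and Corollary \ref{cor:main}(i) take the next step, from commutative to nilpotent, and are the monoid counterparts of the theorems of \cite{JKL} and \cite{SS}.

Our main tool comes from Schneider's study of $\N^\ell$-shift actions \cite[Sections 4 and 5]{Sch}. There a finite coloring is pulled back along a long diagonal shift, which makes it constant on the fibers of that shift. One can then run a greedy marker algorithm as if the action were invertible. Each step uses up some of the invariance, but enough can be supplied in advance. A closely related simulation of local algorithms appears independently in \cite{SWY}. Our observation is that this idea needs no shift, only the finiteness of certain sets that we call \emph{windows}. Finite windows occur for noncommutative monoids, and also for non-free group actions, where the stabilizers can make an orbit look like the orbit of a non-invertible map.

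Two obstacles arise that are absent for $\N^\ell$. The first is that the diagonal shift is central, so pulling back along it costs no new colors. The monoid generated by the two standard generators of the Heisenberg group has no central element other than $1$. We must therefore color the windows afresh, and the number $K$ of colors grows quickly with the amount of invariance required. A greedy algorithm, which takes one step per color, would exhaust the invariance long before finishing. We use instead the color reduction of Cole and Vishkin \cite{CV}, which takes $O(\log^*K)$ steps and so outruns any elementary growth of $K$.

The second obstacle is that periods vary along an orbit, so the periodic part does not split into invariant pieces on which a quotient acts. We argue instead by Noetherian induction on the non-invariant sets of points that have prescribed short loops. Here we borrow the passage to a normalizer quotient from \cite{SS}, and the gluing of a free part to a periodic part at two different scales from \cite{WYZ}.

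\begin{remark}
Our windows must be finite, so we obtain nothing for $\Z\wr\Z$, and Weiss's question in general is not settled here. Nor do we decide hyperfiniteness for finite-to-one monoid actions. We do show in Observation \ref{ob:unbounded} that Theorem \ref{thm:monoids} is false for them.
\end{remark}

In Section \ref{sec:prelim} we collect the facts we need about dimension and define windows. Section \ref{sec:rules} constructs a local rule on a group, and Section \ref{sec:free} runs this rule on the points that have no short nontrivial loops. Section \ref{sec:per} handles the remaining points and contains our main technical result (Theorem \ref{thm:main}). We prove Theorem \ref{thm:monoids} in Section \ref{sec:monoids}, and Theorem \ref{thm:groups} and Corollary \ref{cor:main} in Section \ref{sec:groups}.

\bigskip
\noindent\textbf{Use of AI}. This paper, including its proofs, was produced by an AI system.

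\section{Preliminaries}\label{sec:prelim}

We identify $K\in\N$ with $\{0,\ldots,K-1\}$, and write $\log^*K$ for the number of times $\log_2$ must be applied to $K$ to reach a value at most $1$. Elementary functions are closed under sums, products, exponentiation, and composition. If $f$ is elementary, then $\log^*f(n)\leq\log^*n+O(1)$.

A finitely generated group always comes with a finite symmetric generating set $S$ containing $1$, and we write $B_n:=S^n$. Finitely generated subquotients of a virtually solvable group of finite Pr\"ufer rank are again virtually solvable of finite Pr\"ufer rank, and their Hirsch length is no larger.

\subsection{Borel asymptotic dimension}

Let $\rho$ be the path metric of a bounded degree Borel graph on $X$, and let $Y\subseteq X$ be Borel. Distances in $Y$ will always be measured in $X$. An \emph{$r$-chain} is a finite sequence of points with successive distances at most $r$. The \emph{$r$-components} of $Y$ are the classes of the relation of being joined by an $r$-chain in $Y$. An \emph{$(h,r)$-partition} of $Y$ is a partition into Borel sets $Y_0,\ldots,Y_h$, possibly empty, whose $r$-components have uniformly bounded diameter. We write $\asdim(Y)\leq h$ if $Y$ has an $(h,r)$-partition for every $r\geq1$. For $Y=X$ this is one of the equivalent definitions in \cite[Section 3]{CJMST}.

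\begin{fact}[{\cite[Theorem 1.10]{CJMST}}]\label{fact:union}
If $(\G_n)$ is an increasing sequence of bounded degree Borel graphs on $X$, each of finite Borel asymptotic dimension, then the connectedness relation of $\bigcup_n\G_n$ is hyperfinite. \hfill$\square$
\end{fact}

\begin{fact}[{\cite[4.6]{KST}}]\label{fact:KST}
A Borel graph with all degrees less than $K\in\N$ has a Borel $K$-coloring. \hfill$\square$
\end{fact}

The next fact says that the dynamic asymptotic dimension \cite{GWY} of certain free actions is at most the asymptotic dimension of the group, which is at most its Hirsch length \cite{DS}. We have refined the open cover in the definition to a clopen partition.

\begin{fact}[{\cite[Theorem 1.3 and Lemma 2.1]{CJMST}}]\label{fact:dad}
Let $\Lambda=\langle S\rangle$ be virtually solvable of finite Pr\"ufer rank and Hirsch length at most $h$. Suppose $\Lambda$ acts freely and continuously on a compact zero-dimensional metrizable space $Z$. Then there are a continuous $\varphi:Z\to h+1$ and $D\in\N$ with the following property. If $g_0=1$, $g_{i+1}\in Sg_i$ for $i<k$, and $\varphi(g_0z)=\cdots=\varphi(g_kz)$ for some $z\in Z$, then $g_k\in B_D$. \hfill$\square$
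\end{fact}

We shall also use the usual proof of the finite union theorem \cite{BD}, in the following form.

\begin{lemma}\label{lem:glue}
Let $Y,Z\subseteq X$ be Borel. If $Y$ has an $(h,r)$-partition and $\asdim(Z)\leq h$, then $Y\cup Z$ has an $(h,r)$-partition. In particular, the condition $\asdim\leq h$ is preserved by finite unions.
\end{lemma}

\begin{proof}
Both hypotheses pass to Borel subsets, so we may assume $Y\cap Z=\emptyset$. Let $(Y_i)$ be an $(h,r)$-partition of $Y$ with diameter bound $D$, and let $(Z_i)$ be an $(h,D+2r)$-partition of $Z$ with diameter bound $D'$. Along an $r$-chain in $Y_i\cup Z_i$, consecutive visits to $Z_i$ are at distance at most $D+2r$, so all such visits lie within $D'$ of one another. If there is a visit, every point of the chain is within $D+r$ of one. If there is none, the chain has diameter at most $D$. So the $r$-components of $Y_i\cup Z_i$ have diameter at most $D'+2D+2r$.
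\end{proof}

\subsection{Labeled graphs and windows}

\begin{definition}
Let $\Gamma=\langle S\rangle$ be a finitely generated group. A \emph{$\Gamma$-graph} $\G$ on $X$ consists of a Borel relation $\edge{s}$ on $X$ for each $s\in S$, such that $x\edge{s}y$ if and only if $y\edge{s^{-1}}x$. A \emph{walk} of length $k\geq0$ is a sequence
\[
x_0\edge{s_1}x_1\edge{s_2}\cdots\edge{s_k}x_k,
\]
and its \emph{label} is $s_k\cdots s_1\in\Gamma$. The walk is a \emph{loop at $x$} if $x_0=x_k=x$. Degrees and distances refer to the graph that joins distinct points related by some $\edge{s}$.
\end{definition}

Note that a pair of points may carry several labels, and that a point need not have an edge with every label.

\begin{definition}
The \emph{$n$th window} of the $\Gamma$-graph $\G$ is the graph $W_n$ on $X\times B_n$ that joins $(x,g)$ to $(y,sg)$ whenever $x\edge{s}y$ and $g,sg\in B_n$. Let $w(n)$ be the supremum of the sizes of the components of $W_n$. We call $\G$ \emph{narrow} if $w$ is finite-valued and elementary.
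\end{definition}

A narrow graph has bounded degree, since $w(1)<\infty$. In a graph of bounded degree, quantifiers over walks from a given point preserve Borelness by the Lusin--Novikov theorem, and we use this without comment. For an $\N^\ell$-action labeled in $\Z^\ell$, the map $(x,g)\mapsto((n,\ldots,n)-g)\cdot x$ is constant on the components of $W_n$. Thus a coloring of these components plays the role of the pulled-back colorings of \cite{Sch}.

\section{Colorings and local rules}\label{sec:rules}

Throughout this section and the next, $\Lambda=\langle S\rangle$ is virtually solvable of finite Pr\"ufer rank and Hirsch length at most $h$. It acts on functions with domain $\Lambda$ by $(g\cdot\omega)(a)=\omega(g^{-1}a)$, and we use the same notation for partial functions.

Call $\omega$ \emph{$m$-proper} if $\omega(a)\neq\omega(ab)$ whenever $b\in B_m\setminus\{1\}$ and both values are defined. Each $a$ is subject to $|B_m|-1$ such constraints. Hence if $K\geq|B_m|$, every $m$-proper partial map into $K$ extends greedily to an $m$-proper map $\Lambda\to K$.

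The following is the color reduction of \cite{CV} and \cite{GPS}. We recall the proof because its speed is essential for us.

\begin{lemma}\label{lem:CV}
Fix $m\geq1$. For each $K$ there are $t=O(1+\log^*K)$ and $\psi:K^{B_t}\to|B_m|$ such that for every $m$-proper $\omega:\Lambda\to K$, the map $a\mapsto\psi\big((a^{-1}\cdot\omega)\res B_t\big)$ is $m$-proper. The implied constant does not depend on $K$.
\end{lemma}

\begin{proof}
Write the colors in binary. For $b\in B_m\setminus\{1\}$, let $i(a,b)$ be the first place where $\omega(a)$ and $\omega(ab)$ differ. Recolor $a$ by recording, for each such $b$, the number $i(a,b)$ and the digit of $\omega(a)$ in that place. If $a$ and $ab$ received the same record, then $\omega(a)$ and $\omega(ab)$ would agree in place $i(a,b)$, which they do not. So the new coloring is $m$-proper, and it uses at most $(2\lceil\log_2K\rceil)^{|B_m|}$ colors.

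Once $K$ exceeds a constant, two such steps bring the number of colors below $\log_2K$. Thus $O(1+\log^*K)$ steps leave a constant number of colors. Now remove the colors $\geq|B_m|$ one at a time, giving each point of the top color the least color not used by its neighbors. Every step reads the previous coloring only on $aB_m$, which gives the bound on $t$.
\end{proof}

The next lemma is an instance of Bernshteyn's passage from continuous constructions to local algorithms \cite{Ber}.

\begin{lemma}\label{lem:rule}
There is $D\in\N$ such that for each $K$ there are $T=O(1+\log^*K)$ and $\Phi:K^{B_T}\to h+1$ with the following property. Suppose $\omega:B_{T+D+1}\to K$ is injective, and $g_0=1,g_1,\ldots,g_k\in B_{D+1}$ satisfy $g_{i+1}\in Sg_i$ for $i<k$. If $\Phi\big((g_i\cdot\omega)\res B_T\big)$ does not depend on $i$, then $g_k\in B_D$.
\end{lemma}

\begin{proof}
Let $Z_m$ be the nonempty compact space of $m$-proper maps $\Lambda\to|B_m|$, and let $Z:=\prod_{m\geq1}Z_m$. No element of $B_m\setminus\{1\}$ fixes a point of $Z_m$, so $\Lambda$ acts freely on $Z$. Fix $\varphi$ and $D$ as in Fact \ref{fact:dad}. By compactness there are $M\geq1$ and a function $\varphi_0$ such that
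\[
\varphi(z)=\varphi_0(z_1\res B_M,\ldots,z_M\res B_M)\qquad\text{for all }z\in Z.
\]
Extend $\varphi_0$ arbitrarily to the tuples that do not occur.

Given $K$, let $\psi_m$ and $t_m$ be given by Lemma \ref{lem:CV} for each $m\leq M$, and put $T:=M+\max_mt_m$. For $\eta\in K^{B_T}$, let $\Phi(\eta)$ be the value of $\varphi_0$ on the $M$ functions
\[
a\mapsto\psi_m\big((a^{-1}\cdot\eta)\res B_{t_m}\big),\qquad a\in B_M.
\]

Now let $\omega$ be as in the statement. Since it is injective, $K\geq|B_M|$, so $\omega$ extends to an $M$-proper map $\tilde\omega:\Lambda\to K$. Define $z\in Z$ by $z_m(a):=\psi_m\big((a^{-1}\cdot\tilde\omega)\res B_{t_m}\big)$ for $m\leq M$, choosing $z_m\in Z_m$ arbitrarily for $m>M$. For each $g\in B_{D+1}$ we then have
\[
\varphi(g\cdot z)=\Phi\big((g\cdot\tilde\omega)\res B_T\big)=\Phi\big((g\cdot\omega)\res B_T\big),
\]
and the conclusion follows from the choice of $\varphi$ and $D$.
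\end{proof}

\section{The free part}\label{sec:free}

Given a $\Lambda$-graph $\G$ on $X$ and $R\in\N$, let
\[
\Fr_R(\G):=\{x\in X:\text{every loop at $x$ of length at most $R$ has label }1\}.
\]
We now run the rule of Lemma \ref{lem:rule} on this set, supplying its input from a coloring of a large window.

\begin{proposition}\label{prop:free}
Let $\G$ be a narrow $\Lambda$-graph on $X$. Then there are $R,C\in\N$ and a Borel map $\kappa:X\to h+1$ such that from any point of $\Fr_R(\G)$, at most $C$ points can be reached by walks on which $\kappa$ is constant.
\end{proposition}

\begin{proof}
Let $D$ be as in Lemma \ref{lem:rule}, and put $K_n:=w(n)|B_n|$. This is an elementary function of $n$, so the radius $T$ that the lemma assigns to $K_n$ is $O(1+\log^*n)$. We may therefore fix $n$, and the corresponding $T$ and $\Phi$, so that
\begin{equation}\label{eq:room}
T+2D+2\leq n.
\end{equation}

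The components of $W_n$ are finite, so they form a standard Borel space. Write $[x,a]$ for the component of $(x,a)$. Say that two distinct components \emph{conflict} if their projections to $X$ meet. A component projects to at most $w(n)$ points, and each point lies in the projections of at most $|B_n|$ components. By Fact \ref{fact:KST} there is thus a Borel $K_n$-coloring $c$ of the components under which conflicting ones differ. For $x\in X$ define
\[
\omega_x(a):=c([x,a])\quad(a\in B_n)\qquad\text{and}\qquad\kappa(x):=\Phi(\omega_x\res B_T).
\]

Put $R:=w(n)$, and fix $x_0\in\Fr_R(\G)$. We claim that $\omega_{x_0}$ is injective. If $\omega_{x_0}(a)=\omega_{x_0}(a')$, then $[x_0,a]=[x_0,a']$, since these components would otherwise conflict. A shortest path from $(x_0,a)$ to $(x_0,a')$ in $W_n$ then gives a loop at $x_0$ of length less than $R$ with label $a'a^{-1}$. Hence $a=a'$.

Next let $x_0\edge{s_1}\cdots\edge{s_k}x_k$ be a walk on which $\kappa$ is constant, and write $g_i:=s_i\cdots s_1$. We show that every $g_i$ lies in $B_D$. If not, we may shorten the walk so that $g_0,\ldots,g_k\in B_{D+1}$ and $g_k\notin B_D$. Fix $i\leq k$ and $b\in B_T$. By \eqref{eq:room}, the points $(x_j,\,g_jg_i^{-1}b)$ for $j\leq i$ all belong to $X\times B_n$, so they lie in a single component of $W_n$. Comparing $j=0$ with $j=i$ gives $\omega_{x_i}(b)=\omega_{x_0}(g_i^{-1}b)$. Therefore
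\[
\kappa(x_i)=\Phi\big((g_i\cdot\omega_{x_0})\res B_T\big)\qquad\text{for all }i\leq k,
\]
and Lemma \ref{lem:rule} gives $g_k\in B_D$, a contradiction.

It follows that $(x_k,g_k)$ lies in the component of $(x_0,1)$ in $W_D$, so we can take $C:=w(D)$.
\end{proof}

\section{Periodicity}\label{sec:per}

In this section $\Gamma=\langle S\rangle$ is virtually solvable of finite Pr\"ufer rank and Hirsch length $h$, and $\G$ is a $\Gamma$-graph of bounded degree on $X$.

Call a family $\LL$ of subgroups of $\Gamma$ \emph{Noetherian} if it contains $\Gamma$, is closed under conjugation and arbitrary intersections, and has no infinite strictly increasing chain. Given such a family and a finite $F\subseteq\Gamma$, write $\cl(F)$ for the least member of $\LL$ containing $F$. For $j\in\N$, let
\[
X(F,j):=\{x\in X:\text{each $f\in F$ is the label of a loop at $x$ of length at most $j$}\}.
\]

\begin{definition}\label{df:derived}
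Let $F\subseteq\Gamma$ be finite, let $j\in\N$ and $r\geq1$, and write $L:=\cl(F)$. Let $N(L)$ be the normalizer of $L$ in $\Gamma$, let $S'$ be the image of $N(L)\cap B_r$ in $N(L)/L$, and let $\Lambda:=\langle S'\rangle$. The \emph{derived graph} $\G[F,j,r]$ is the following $\Lambda$-graph on $X(F,j)$. We put $x\edge{\lambda}y$ if there is a walk in $\G$ from $x$ to $y$, of length at most $r$, whose label lies in $N(L)$ and has image $\lambda$. This walk may leave $X(F,j)$.
\end{definition}

Here is our main technical result.

\begin{theorem}\label{thm:main}
If $\LL$ is a Noetherian family for which every derived graph $\G[F,j,r]$ is narrow, then $\asdim(X)\leq h$.
\end{theorem}

\begin{proof}
Since $X=X(\emptyset,0)$, it will suffice to show that $\asdim X(F,j)\leq h$ for all $F$ and $j$. We argue by Noetherian induction on $L:=\cl(F)$. So assume that $\asdim X(F',j')\leq h$ for all $F'$ and $j'$ with $\cl(F')\supsetneq L$, and fix $r\geq1$.

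Apply Proposition \ref{prop:free} to $\G':=\G[F,j,r]$ to obtain $R$, $C$, and $\kappa$. Put $R':=\max\{rR,\,j+2r\}$, and define
\[
Y:=\{x\in X(F,j):\text{every loop of $\G$ at $x$ of length at most $R'$ has its label in }L\}.
\]
Then
\[
X(F,j)\setminus Y\ \subseteq\bigcup_{g\in B_{R'}\setminus L}X(F\cup\{g\},R').
\]
This union is finite, so $\asdim\big(X(F,j)\setminus Y\big)\leq h$ by the inductive hypothesis and Lemma \ref{lem:glue}. By the same lemma, it remains to find an $(h,r)$-partition of $Y$.

Suppose $x,y\in Y$ are joined by a walk of length at most $r$ with label $u$. We claim that $u\in N(L)$. Given $f\in F$, walk from $x$ to $y$, traverse a loop at $y$ of length at most $j$ with label $f$, and return. This is a loop at $x$ of length at most $R'$, so its label $u^{-1}fu$ lies in $L$. Thus $F\subseteq uLu^{-1}$. Since $uLu^{-1}\in\LL$, it follows that $L\subseteq uLu^{-1}$. Exchanging $x$ and $y$ gives $L\subseteq u^{-1}Lu$, which proves the claim.

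Consequently every $r$-chain in $Y$ is a walk in $\G'$. Moreover, a loop of $\G'$ at $x\in Y$ of length at most $R$ comes from a loop of $\G$ at $x$ of length at most $rR$. The label of the latter lies in $L$, so the label of the former is trivial. This shows $Y\subseteq\Fr_R(\G')$. Hence each $r$-component of each set $Y\cap\kappa^{-1}(i)$ has at most $C$ points, and so has diameter at most $rC$. These sets form the required partition.
\end{proof}

For virtually polycyclic groups, narrowness passes automatically to derived graphs. To see this we need a crude bound on subgroup distortion.

\begin{lemma}\label{lem:distortion}
Let $\Gamma$ be virtually polycyclic, let $F\subseteq\Gamma$ be finite, and let $H:=\langle F\rangle$. There is an elementary function $\delta$ such that every element of $H\cap B_n$ is a product of at most $\delta(n)$ elements of $F\cup F^{-1}$.
\end{lemma}

\begin{proof}
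The statement does not depend on the finite generating sets chosen for $\Gamma$ and $H$. We induct on the length of a subnormal series for $\Gamma$ whose factors are finite or infinite cyclic, the trivial group being immediate. Let $\Gamma_1\trianglelefteq\Gamma$ be the first term. Both $\Gamma_1$ and $H\cap\Gamma_1$ are finitely generated.

Given $\eta\in H\cap B_n$, there is $\eta'\in H$ of $F$-length $O(n)$ with the same image in $\Gamma/\Gamma_1$. Indeed, we can take one of finitely many coset representatives if this quotient is finite, and a power of one fixed element if it is infinite cyclic. So $\eta'^{-1}\eta\in H\cap\Gamma_1$ has length $O(n)$ in $\Gamma$. Its length in $\Gamma_1$ is $O(n)$ in the first case. In the second it is $2^{O(n)}$, since $\Gamma=\Gamma_1\rtimes\Z$ and conjugation by the generator of $\Z$ or its inverse multiplies lengths in $\Gamma_1$ by at most a constant. Now apply the inductive hypothesis to $H\cap\Gamma_1\leq\Gamma_1$.
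\end{proof}

\begin{corollary}\label{cor:polycyclic}
If $\Gamma$ is virtually polycyclic of Hirsch length $h$, then every narrow $\Gamma$-graph has Borel asymptotic dimension at most $h$.
\end{corollary}

\begin{proof}
The family of all subgroups of $\Gamma$ is Noetherian, and for it $\cl(F)=\langle F\rangle$. Fix $F$, $j$, and $r$, use the notation of Definition \ref{df:derived}, and let $\delta$ be as in Lemma \ref{lem:distortion}. Write $W_n'$ for the $n$th window of $\G[F,j,r]$. For each $\lambda\in(S')^n$, choose a representative $\sigma(\lambda)\in N(L)\cap B_{rn}$.

Consider an edge of $W_n'$ from $(x,\lambda)$ to $(y,\lambda')$, witnessed by a walk in $\G$ with label $u$. The element $\sigma(\lambda')\sigma(\lambda)^{-1}u^{-1}$ lies in $L\cap B_{2rn+r}$. Since $y\in X(F,j)$, it is the label of a loop at $y$ of length at most $j\delta(2rn+r)$. Following the walk and then this loop connects $(x,\sigma(\lambda))$ to $(y,\sigma(\lambda'))$ in the window $W_{n'}$ of $\G$, where
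\[
n':=rn+r+j\delta(2rn+r).
\]
So $(x,\lambda)\mapsto(x,\sigma(\lambda))$ injects each component of $W_n'$ into a component of $W_{n'}$. As $w(n')$ is elementary in $n$, the derived graph is narrow, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Monoids of polynomial growth}\label{sec:monoids}

Let $P$ be a cancellative monoid of polynomial growth with finite generating set $\Sigma$, and write $|p|$ for the $\Sigma$-length of $p\in P$. By \cite{Gri} we may regard $P$ as a submonoid of its virtually nilpotent group of fractions $\Gamma$, which is generated by $S:=\Sigma\cup\Sigma^{-1}\cup\{1\}$. We first find a substitute for the diagonal shift, starting from a quantitative form of the standard proof of the Ore condition.

\begin{lemma}\label{lem:ore}
There is a constant $C\geq1$ such that for all $N\geq1$ and $a,b\in P$ with $|a|,|b|\leq N$, there are $c,d\in P$ with $ca=db$ and $|c|,|d|\leq CN^2$.
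\end{lemma}

\begin{proof}
By polynomial growth, we can choose an integer $C$ so that for every $N\geq1$, fewer than $2^{CN}$ elements of $P$ have length at most $CN^2$. Then two distinct words of length $CN$ in the two letters $a,b$ have the same value in $P$. Cancel their longest common final segment. The remaining words are nonempty and end in different letters, which gives $ca=db$.
\end{proof}

\begin{lemma}\label{lem:shift}
There are an elementary function $N$ and elements $p_n\in P$ such that for all $g\in B_n$ we have $p_ng\in P$ and $|p_ng|\leq N(n)$.
\end{lemma}

\begin{proof}
List $B_n$ as $g_0=1,g_1,\ldots$ so that each $g_i$ with $i>0$ has the form $gs$ or $gs^{-1}$, where $g$ occurs earlier and $s\in\Sigma$. We go through the list, maintaining $p\in P$ and $N\geq1$ such that $pg$ belongs to $P$ and has length at most $N$ for every $g$ considered so far. Begin with $p=1$ and $N=1$.

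If $g_i=gs$, keep $p$. If $g_i=gs^{-1}$, use Lemma \ref{lem:ore} to find $c,d\in P$ of length at most $CN^2$ with $c(pg)=ds$, and replace $p$ by $cp$; then $cpg_i=d\in P$. In both cases we may replace $N$ by $(C+1)N^2$. There are at most $|S|^n$ steps, so the final value of $N$ is elementary in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monoids}]
Let $P$ act on $X$ by Borel maps, with every element of $\Sigma$ acting by an at most $k$-to-one map. Make the graph of the action into a $\Gamma$-graph by putting $x\edge{s}sx$ and $sx\edge{s^{-1}}x$ for $s\in\Sigma$. Given $n$, define
\[
\theta:X\times B_n\to X,\qquad\theta(x,g):=(p_ng^{-1})x,
\]
which makes sense because $p_ng^{-1}\in P$. If $s\in\Sigma$ and $g,sg\in B_n$, then $\big(p_n(sg)^{-1}\big)s=p_ng^{-1}$ in $P$, so $\theta(sx,sg)=\theta(x,g)$. Thus $\theta$ is constant on the components of $W_n$. Its fibers have at most $|B_n|k^{N(n)}$ elements, so the graph is narrow. Since $\Gamma$ is virtually polycyclic, Corollary \ref{cor:polycyclic} completes the proof.
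\end{proof}

Shinko, Weilacher, and Yu \cite{SWY} asked whether actions of finitely generated commutative monoids have finite asymptotic dimension in the classical sense, and this was confirmed for bounded-to-one actions in \cite{Wang1,WYZ}. The familiar Ramsey argument for shift graphs shows that the bound on fibers is needed, both there and in Theorem \ref{thm:monoids}.

\begin{observation}\label{ob:unbounded}
There is a finite-to-one action of $\N^2$ on a countable set whose graph has infinite asymptotic dimension.
\end{observation}

\begin{proof}
Let $X$ be the disjoint union over $m\in\N$ of the power sets of $m$. On each of these, let $T_1$ delete the least element of a set and let $T_2$ delete the greatest, with both fixing $\emptyset$. These maps commute and are finite-to-one.

Suppose $X$ is partitioned into finitely many sets, and let $D\in\N$. By Ramsey's theorem, for large $m$ there are $a_0<\cdots<a_{2D+1}<m$ such that all $(D+1)$-element subsets of $\{a_0,\ldots,a_{2D+1}\}$ belong to the same piece. The sets $b_i:=\{a_i,\ldots,a_{i+D}\}$ for $i\leq D+1$ form a $2$-chain in that piece, since $T_1b_i=T_2b_{i+1}$. An edge adds or removes one element, and $b_0\cap b_{D+1}=\emptyset$, so these two sets are at distance greater than $D$.
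\end{proof}

\section{Groups}\label{sec:groups}

\subsection{Extensions with thin kernel}

\begin{proof}[Proof of Theorem \ref{thm:groups}(ii)]
Let $N\trianglelefteq G$ be thin, as witnessed by the elementary function $f$, and let $\pi:G\to\Gamma:=G/N$ be the quotient map. Let $\Sigma\ni1$ be a finite symmetric generating set for $G$, and put $S:=\pi[\Sigma]$. Given a Borel action of $G$ on $X$, define a $\Gamma$-graph by $x\edge{\pi(t)}tx$ for $t\in\Sigma$.

Fix $n$, and choose a lift $\sigma(g)\in G$ of each $g\in B_n$. As $(x,g)$ moves along an edge of $W_n$, the point $\sigma(g)^{-1}x$ is moved by an element $\sigma(\pi(t)g)^{-1}t\sigma(g)$ of $N$. There are at most $|\Sigma||B_n|$ such elements, and they generate a group of order at most $f(|\Sigma||B_n|)$. Hence $w(n)\leq|B_n|f(|\Sigma||B_n|)$. The graph is narrow, and Corollary \ref{cor:polycyclic} applies.
\end{proof}

\subsection{Solvable linear groups over $\Q$}

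Here the family of all subgroups need not be Noetherian, so we must choose a smaller one. We begin with a standard estimate.

\begin{lemma}\label{lem:index}
Let $A$ be nilpotent of class at most $c$ and Pr\"ufer rank at most $k$, let $D\leq A$, and let $e\geq1$. If $A$ is generated by elements whose $e$th powers lie in $D$, then $[A:D]\leq e^{kc^2}$.
\end{lemma}

\begin{proof}
Let $(\gamma_i)$ be the lower central series of $A$. Modulo $\gamma_{i+1}$, the group $\gamma_i$ is generated by the commutators $[a_1,\ldots,a_i]$ of the given generators, and these commutators are multiplicative in each variable. So the $e^i$th power of each is congruent to $[a_1^e,\ldots,a_i^e]\in D\cap\gamma_i$. The abelian group $\gamma_i/(D\cap\gamma_i)\gamma_{i+1}$ therefore has exponent dividing $e^i$, and so has order at most $e^{ik}$. This order is $[D\gamma_i:D\gamma_{i+1}]$, and we multiply over $1\leq i\leq c$.
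\end{proof}

Now let $\Gamma=\langle S\rangle$ be a finitely generated virtually solvable subgroup of $\GL_d(\Q)$. By the Lie--Kolchin--Mal'cev theorem, it has a normal subgroup of finite index that is triangularizable over $\overline{\Q}$. The unipotent elements of that subgroup form a normal subgroup $U$ of $\Gamma$, and $\Gamma/U$ is virtually abelian. The group $U$ is conjugate in $\GL_d(\Q)$ to a group of unitriangular matrices, so it is nilpotent of class at most $d$ and Pr\"ufer rank at most $d^2$. In particular, $\Gamma$ has finite Pr\"ufer rank.

For $D\leq U$, let
\[
\sqrt D:=\{u\in U:u^e\in D\text{ for some }e\geq1\}.
\]
This is a subgroup by Lemma \ref{lem:index}, and we call $D$ \emph{isolated} if $D=\sqrt D$. Define
\[
\LL:=\{L\leq\Gamma:L\cap U\text{ is isolated}\}.
\]

\begin{lemma}\label{lem:family}
The family $\LL$ is Noetherian. If $F\subseteq\Gamma$ is finite, $H:=\langle F\rangle$, and $D:=H\cap U$, then $\cl(F)=H\sqrt D$.
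\end{lemma}

\begin{proof}
Clearly $\LL$ contains $\Gamma$ and is closed under conjugation and intersections. Suppose $D_1\leq D_2\leq U$ have the same Hirsch length. Since $D_1$ is subnormal in $D_2$, there is a series from $D_1$ to $D_2$ with torsion factors, and so $D_2\leq\sqrt{D_1}$. Hence increasing chains of isolated subgroups stabilize. So do increasing chains of subgroups of $\Gamma/U$. If $L\leq L'$ have the same intersection with $U$ and the same image in $\Gamma/U$, then $L=L'$. Thus $\LL$ is Noetherian.

For the second claim, $H$ normalizes $\sqrt D$, and $H\sqrt D\cap U=\sqrt D$ is isolated. Every member of $\LL$ that contains $F$ also contains $H$ and $\sqrt D$.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $F$ and $H$ be as in Lemma \ref{lem:family}, let $L:=\cl(F)$, and put $L_m:=\langle H,\,L\cap B_m\rangle$. Then $[L_m:H]$ is finite and is an elementary function of $m$.
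\end{lemma}

\begin{proof}
Write $D:=H\cap U$. The group $Q:=\sqrt D\cap\GL_d(\Z)$ is finitely generated, since solvable subgroups of $\GL_d(\Z)$ are polycyclic. By Lemma \ref{lem:index}, $D\cap Q$ has finite index in $Q$. So there is $q\geq1$ such that $u^q\in D$ for all $u\in Q$. Let $k\geq1$ be a common denominator for the entries of the matrices in $S$.

The groups $L$ and $H$ have the same image in $\Gamma/U$. By Lemma \ref{lem:distortion} applied to $\Gamma/U$, there is $m'$, elementary in $m$, such that every element of $L\cap B_m$ can be written as $\eta v$ with $\eta\in H$ and
\[
v\in V:=\sqrt D\cap B_{m'}.
\]
Each $v\in V$ has the form $1+\nu$, where $\nu^d=0$ and $\nu$ has entries in $k^{-m'}\Z$. Put $e_0:=d!\,k^{dm'}$. For $1\leq i<d$, the integer $\binom{e_0}{i}=\frac{e_0}{i}\binom{e_0-1}{i-1}$ is divisible by $k^{dm'}$. Therefore the unipotent matrix
\[
v^{e_0}=\sum_{i<d}\binom{e_0}{i}\nu^i
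\]
has integer entries and belongs to $Q$. So $v^e\in D$ for all $v\in V$, where $e:=qe_0$.

Let $A\leq U$ be generated by $D$ and all $H$-conjugates of elements of $V$. Since $H$ normalizes $D$, the $e$th powers of these generators lie in $D$. Also $H$ normalizes $A$, and we have $H\cap A=D$ and $L_m\leq HA$. By Lemma \ref{lem:index},
\[
[L_m:H]\leq[HA:H]=[A:D]\leq e^{d^4},
\]
which is elementary in $m$.
\end{proof}

\begin{proposition}\label{prop:linear}
Every Borel action of $\Gamma$ has Borel asymptotic dimension at most the Hirsch length of $\Gamma$.
\end{proposition}

\begin{proof}
Given an action on $X$, let $\G$ be the $\Gamma$-graph with $x\edge{s}sx$ for $s\in S$. By Theorem \ref{thm:main} and Lemma \ref{lem:family}, it will suffice to show that each $\G[F,j,r]$ is narrow. Note that $H:=\langle F\rangle$ fixes every point of $X(F,j)$. With the notation of Definition \ref{df:derived}, choose a representative $\sigma(\lambda)\in N(L)\cap B_{rn}$ for each $\lambda\in(S')^n$.

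Let $(x_0,\lambda_0),\ldots,(x_k,\lambda_k)$ be a path in the $n$th window of $\G[F,j,r]$. Thus $x_i=u_ix_{i-1}$ for some $u_i\in N(L)\cap B_r$ with image $\lambda_i\lambda_{i-1}^{-1}$. Put $z_i:=\sigma(\lambda_0)\sigma(\lambda_i)^{-1}x_i$. Then $z_0=x_0$, and $z_i$ is the image of $z_{i-1}$ under
\[
\sigma(\lambda_0)\,\sigma(\lambda_i)^{-1}\,u_i\,\sigma(\lambda_{i-1})\,\sigma(\lambda_0)^{-1}\ \in\ L\cap B_m,\qquad m:=4rn+r.
\]
So $z_k$ lies in the orbit $L_mx_0$, which has at most $[L_m:H]$ points because $H$ fixes $x_0$. Given $\lambda_0$, the pair $(x_k,\lambda_k)$ is determined by $(z_k,\lambda_k)$. Hence the component of $(x_0,\lambda_0)$ has at most $|S'|^n[L_m:H]$ elements, and this is elementary in $n$ by Lemma \ref{lem:roots}.
\end{proof}

\subsection{The proofs of Theorem \ref{thm:groups}(i) and Corollary \ref{cor:main}}

A finitely generated virtually solvable group of finite Pr\"ufer rank is minimax \cite[Chapter 10]{LR}. By a theorem of Kropholler and Lorensen \cite{KL}, it is then a quotient of a virtually torsion-free, virtually solvable minimax group, and such groups are linear over $\Q$ \cite[Chapter 5]{LR}. Passing to the subgroup generated by lifts of the generators gives the following.

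\begin{fact}\label{fact:cover}
Every finitely generated virtually solvable group of finite Pr\"ufer rank is a quotient of a finitely generated virtually solvable subgroup of some $\GL_d(\Q)$. \hfill$\square$
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:groups}(i)]
An action of a quotient of $\Gamma$ is an action of $\Gamma$ with the same graph. Now use Fact \ref{fact:cover} and Proposition \ref{prop:linear}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Write the monoid or group as an increasing union of finite sets $\Sigma_n$. The graphs joining $x$ to $sx$ for $s\in\Sigma_n$ increase with $n$ and have bounded degree. Each has finite Borel asymptotic dimension by Theorem \ref{thm:monoids} or Theorem \ref{thm:groups}. So (i) and (ii) follow from Fact \ref{fact:union}.

It remains to check the examples. Abelian groups of finite exponent are thin. So is any direct power of a finite group $A$, since its $m$-generated subgroups embed in $A^{|A|^m}$. Thinness passes to subgroups. It also passes to extensions, because a subgroup of index $i$ in an $m$-generated group is generated by at most $mi$ elements. Hence solvable groups of finite exponent are thin, and each of the iterated wreath products in the statement has a thin normal subgroup with quotient $\Gamma$. Its finitely generated subgroups therefore satisfy Theorem \ref{thm:groups}(ii), as do all polycyclic groups.

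Finally, let $G$ be a finitely generated amenable subgroup of $\GL_d(K)$. By the Tits alternative \cite{Tits}, $G$ is virtually solvable. If $K=\overline{\Q}$, then the entries of $G$ lie in a number field, so $G$ is linear over $\Q$ and Theorem \ref{thm:groups}(i) applies. If $K$ has positive characteristic, then the Lie--Kolchin--Mal'cev theorem again gives a unipotent normal subgroup with virtually abelian quotient. This subgroup is now nilpotent of finite exponent, hence thin, so Theorem \ref{thm:groups}(ii) applies.
\end{proof}

\end{document}
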